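\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathbb A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[]{Entropy, dynamical degrees and periodic points\\ of isolated invariant sets in $\C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isolated (i.e., locally maximal) compact invariant set of an injective holomorphic map in $\C^k$ carries finitely many ergodic measures of maximal entropy, that all of them are hyperbolic, and that they describe the distribution of the periodic points. The entropy is the logarithm of an algebraic integer and does not change under small perturbations. Nothing is assumed on the shape of the domain or on the dynamical degrees. In particular, every H\'enon-like map, in any dimension, has a unique measure of maximal entropy, and its saddle points equidistribute. The proof rests on a Schwarz lemma for random perturbations whose size decays slowly in the past.
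\end{abstract}

\maketitle

\noindent
{\bf Notation.} $\B^s$ is the unit ball of $\C^s$ and $\omega:=\ddc\|x\|^2$ is the K\"ahler form of $\C^k$. Positive forms are strongly positive, and \emph{strictly} positive means in the interior of this cone. The mass of a positive form $S$ on a set $K$ is $\|S\|_K$. A smooth form is \emph{flat} at a point if it vanishes there to infinite order. We write $\lesssim$, $\gtrsim$ and $\asymp$ for inequalities up to constants which do not depend on the time $n$. Dimensions, and multiplicities of Lyapunov exponents, are complex. The one-point system counts as Bernoulli.

\section{Introduction}

The entropy of an automorphism of a compact K\"ahler manifold is the logarithm of its largest dynamical degree \cite{Gromov,Yomdin}. When this degree is strictly larger than the others, the measures of maximal entropy are hyperbolic \cite{deThelin}. When moreover the action on cohomology is simple, there is only one such measure and the periodic points equidistribute towards it \cite{dTD,LZ2}. For polynomial automorphisms of $\C^2$, this picture goes back to \cite{BLS1,BLS2}.

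Outside of the algebraic and compact settings, the theory has been developed for \emph{H\'enon-like maps}. These are injective holomorphic maps sending a vertical part of a convex product $M\times N\subset\C^p\times\C^{k-p}$ to a horizontal part, see \cite[Definition 3.1]{BDR}. The case $k=2$ is due to Dujardin \cite{Dujardin}. In any dimension, Dinh and Sibony \cite{DS} defined the main dynamical degree $d$ and constructed a mixing measure of maximal entropy $\log d$. Bianchi, Dinh and Rakhimov \cite{BDR} proved that the other dynamical degrees increase up to $d$ and then decrease. Assuming that they are all strictly smaller than $d$, the measure is hyperbolic \cite{DNS} and the saddle points equidistribute \cite{LZ1}.

These results need two kinds of hypotheses. The convex product structure replaces cohomology, and provides the closed currents on which the proofs are based. The gap between the degrees provides exponential estimates. It can fail: if $H$ is a H\'enon map of $\C^2$, the map $(x,z)\mapsto(H(x),2z)$ satisfies $d_1^+=d_2^+$ in the notation of \cite{BDR}. We show here that both hypotheses can be replaced by a single topological condition.

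\medskip

Let $\Omega\subset\C^k$ be open and let $f\colon\Omega\to\C^k$ be holomorphic and injective. A non-empty compact set $\Lambda$ is an \emph{isolated invariant set} if it has a compact neighbourhood $W\subset\Omega$ such that $\Lambda$ is the set of points whose full orbit is defined and stays in $W$. We call $W$ an \emph{isolating neighbourhood}. Denote by $P_n$ the set of fixed points of $f^n$ in $\Lambda$, counted with multiplicity. It is a compact analytic set, hence it is finite. The following is our main result.

\begin{theorem}\label{t:main}
Let $\Lambda$ be an isolated invariant set of $f$, of topological entropy $h$. Then there is an integer $q\geq1$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] The map $f^q$ has finitely many ergodic measures of maximal entropy $\mu_1,\ldots,\mu_m$ on $\Lambda$. Each of them is Bernoulli and has no zero Lyapunov exponent.
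\item[{\rm (ii)}] We have
\[
e^{-hqn}\sum_{x\in P_{qn}}\delta_x\to\mu_1+\cdots+\mu_m\quad\mbox{ as }n\to\infty,
\]
and the same holds if only the hyperbolic periodic points are counted.
\end{enumerate}
Moreover, $e^h$ is an algebraic integer, and the entropy of the maximal invariant subset of $W$ is the same for all holomorphic maps close enough to $f$ on $\Omega$.
\end{theorem}

There is no such statement in real dynamics. For instance, the set of bounded orbits of a real H\'enon map is isolated whenever it is non-empty, and its entropy varies with the parameters.

The dynamical degrees of type I of \cite{BDR} make sense in this generality. Set $W_n:=W\cap f^{-1}(W)\cap\ldots\cap f^{-n}(W)$ and, for $0\leq s\leq k$,
\[
\lambda_s:=\limsup_{n\to\infty}(\lambda_{s,n})^{1/n},\quad\mbox{ where }\quad\lambda_{s,n}=\lambda_{s,n}(W):=\int_{W_n}(f^n)^*\omega^s\wedge\omega^{k-s}.
\]
If $W'$ is another isolating neighbourhood of $\Lambda$, there is an $m$ such that $f^m(W_{n+2m})\subset W'_n$ for all $n$. Hence
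\begin{equation}\label{e:shift}
\lambda_{s,n+2m}(W)\lesssim\lambda_{s,n}(W'),
\end{equation}
and $\lambda_s$ only depends on $\Lambda$. Recall that $\Lambda$ is \emph{chain mixing} if, for every $\eps>0$, any two of its points are joined in $\Lambda$ by $\eps$-pseudo-orbits of every large length. The monotonicity of the degrees holds for such sets.

\begin{theorem}\label{t:degrees}
Assume in addition that $\Lambda$ is chain mixing. Then one can take $q=m=1$ in Theorem \ref{t:main}, and there is an integer $0\leq p\leq k$ such that
\[
\lambda_0\leq\ldots\leq\lambda_p=e^h\geq\ldots\geq\lambda_k.
\]
More precisely, $\lambda_{p,n}\asymp e^{hn}$, while $\sum_ne^{-hn}\lambda_{s,n}<\infty$ for $s\neq p$. The measure of maximal entropy has $p$ positive and $k-p$ negative Lyapunov exponents.
\end{theorem}

For H\'enon-like maps, no assumption at all is needed.

\begin{corollary}\label{c:henon}
Let $f$ be any H\'enon-like map on $M\times N\subset\C^p\times\C^{k-p}$, of main dynamical degree $d$. Then its equilibrium measure $\mu$ is its unique measure of maximal entropy. It is Bernoulli, and it has $p$ positive and $k-p$ negative exponents. Among the $d^n$ fixed points of $f^n$, all but $o(d^n)$ are saddles with $p$ expanding multipliers, and they equidistribute towards $\mu$.
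\end{corollary}

We do not prove that $\lambda_s<\lambda_p$ for $s\neq p$, we obtain no speed of convergence, and we do not treat non-injective maps.

\medskip

Let us describe the proof. We compose $f$ at each step with a small random affine map. As $\Lambda$ is isolated, the number of periodic points does not depend on these perturbations. On each chain class, the averaged push-forward operator on forms is compact and positive. Using the maximum principle on the space of periodic orbits, we show that its spectral radius is maximal in exactly one dimension $p$, and that the leading eigenforms are closed. They play the role of the horizontal and vertical forms of the H\'enon-like theory.

The main point is to exclude zero exponents, since no exponential estimate is available for $f$ itself. Consider a time interval of length $n$, and perturb the $i$-th step by an amount of order $e^{-\eps(n-i)}$. We prove that the volume growth of discs of dimension $s<p$ is then smaller than that in dimension $p$ by a factor $n^{4k-c/\eps}$, where $c>0$ does not depend on $\eps$. On the other hand, local unstable manifolds survive such perturbations for \emph{every} $\eps>0$, because the remaining directions grow subexponentially. Taking $\eps$ small, we see that a measure with fewer than $p$ positive exponents produces a summable proportion of the expected number of unstable discs. It cannot have maximal entropy. The same argument applies to $f^{-1}$.

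Several ingredients are borrowed. Testing deformations of currents against forms with positive $\ddc$ is the method of \cite{DS,DNS}. Taflin \cite{Taflin} used small automorphisms in a related way to construct attracting currents in $\mathbb P^k$. Lemma \ref{l:stokes} below is the integration by parts of \cite[Proposition 4.1]{BDR}, and the way we close up a current in Proposition \ref{p:discs} comes from \cite[Theorem 2.1]{BDR}. Bounding entropy by the growth of unstable discs is Newhouse's idea \cite{Newhouse1}. The passage from hyperbolicity and an exact count of periodic points to uniqueness and equidistribution is due to Luo and Zhou \cite{LZ2,LZ3}.

\subsection*{Organization of the paper}
Section \ref{s:chains} introduces the perturbations and the chain classes. The index $p$ and the closed eigenforms are constructed in Section \ref{s:forms}. In Section \ref{s:decay} we prove the decay estimates and the monotonicity of the degrees. Hyperbolicity is established in Section \ref{s:hyperbolic}, and the proofs of the results above are completed in Section \ref{s:periodic}.

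\section{Perturbations and chain classes}\label{s:chains}

We fix $f$, $\Lambda$ and $W$ as in the Introduction, and let $U$ be the interior of $W$. For $a=(a',a'')$ in $\A:=\C^k\times{\rm End}(\C^k)$, set
\[
f_a(x):=f(x)+a'+a''f(x).
\]
An \emph{$r$-chain} is a sequence of points of $U$ such that $x_i=f_{a_i}(x_{i-1})$ with $|a_i|<r$. For $\xi=(a_1,\ldots,a_n)$ we write $f_\xi:=f_{a_n}\circ\cdots\circ f_{a_1}$. By compactness, there is $0<r_0<1/2$ such that all bi-infinite $r_0$-chains stay in a fixed compact subset of $U$. This property is inherited, with the same $r_0$, by $f^q$ and $U_q:=\bigcap_{0\leq i<q}f^{-i}(U)$, since a chain of $f^q$ in $U_q$ gives a chain of $f$ in $U$.

\begin{lemma}\label{l:classes}
After replacing $(f,U)$ by some $(f^q,U_q)$, there are $0<r<r'\leq r_0$ and finitely many disjoint open sets $V\Subset U$, called classes, with the following properties.
\begin{enumerate}
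\item[{\rm (i)}] An $r$-chain with both ends in $V$ lies in $V$. If $K\subset V$ is compact and $n$ is large enough, any two points of $K$ are joined by an $r$-chain of length $n$.
\item[{\rm (ii)}] The maximal invariant subset $\Lambda_V$ of $\overline V$ is non-empty and contained in $V$. Every ergodic measure on $\Lambda$ is supported by one of the sets $\Lambda_V$.
\item[{\rm (iii)}] Let $P_n(V):=P_n\cap V$. There is a ramified covering $Z_n$ of $\{|a|<r'\}^n$, of degree $\#P_n(V)$, whose fibre over $\xi$ consists of periodic chains with parameters $\xi$. When all the $|a_i|$ are smaller than $r$, these are exactly the periodic chains lying in $V$.
\end{enumerate}
If $\Lambda$ is chain mixing, one can take $q=1$, there is only one class, and $\Lambda_V=\Lambda$.
\end{lemma}

\begin{proof}
Let $\Rc$ be the set of recurrent points of $f$ in $\Lambda$. They are recurrent for every iterate. For $q\geq1$ and $r_0/2<t\leq r_0$, say that two points of $\Rc$ are $(q,t)$-equivalent if each is joined to the other by a $t$-chain of $f^q$ in $U_q$. Two points at distance less than $r_0/2$ are equivalent, so the number of equivalence classes is bounded independently of $(q,t)$. Choose $(q,r')$ for which this number is maximal, replace $(f,U)$ by $(f^q,U_q)$, and fix $r_0/2<r<r'$. By maximality, the partition of $\Rc$ does not change if we replace $r'$ by $r$, or $f$ by an iterate.

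For $x\in\Rc$, let $V$ (resp.\ $V'$) be the union of the $r$-chains (resp.\ $r'$-chains) from $x$ to $x$. These sets are relatively compact in $U$. They are open, since a point of a chain can be moved slightly by modifying the two adjacent parameters. They only depend on the equivalence class of $x$, and $V\cap\Rc=V'\cap\Rc$.

The first assertion in (i) is clear. The points $x$ and $f(x)$ are equivalent. So, by maximality, they are joined by $r$-chains whose length is a multiple of any given integer. As they are also joined by a chain of length $1$, the lengths of the loops at $x$ have greatest common divisor $1$. The second assertion in (i) follows by compactness.

A recurrent point in $\overline V$ is joined to and from nearby points of $V$, hence belongs to $V$. The two limit sets of an orbit in $\overline V$ contain recurrent points, so this orbit lies in $V$. Almost every point for an ergodic measure is recurrent, and its orbit lies in one class and is dense in the support. This gives (ii).

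Let $Z_n$ be the set of $(\xi,x_0)$ such that the chain with parameters $\xi$ starting at $x_0$ lies in $V'$ and has period $n$. It is a manifold, since the equation is a submersion in $a'_n$. Its projection to $\{|a|<r'\}^n$ is proper. Indeed, periodic chains stay in a compact subset of $U$, and a limit of periodic chains in $V'$, whose parameters satisfy $|a_i|<r'$, is again in $V'$. The fibres are compact analytic subsets of $\C^k$, hence finite. So $Z_n$ is a ramified covering. The same holds for $V$ over $\{|a|<r\}^n$. The two coverings have the same fibre over $0$, and (iii) follows.

When $\Lambda$ is chain mixing, there is one equivalence class for every $(q,t)$, and the last assertion follows.
\end{proof}

Until the end of Section \ref{s:hyperbolic}, we work with the iterate given by Lemma \ref{l:classes} and we fix a class $V$.

\medskip

Let $\varpi_1$ be a smooth radial probability measure on $\A$, whose density is positive on $\{|a|<1\}$ and vanishes elsewhere. Let $\varpi_t$ be its image by $a\mapsto ta$. If $v$ is plurisubharmonic (psh), the mean $m(t):=\int v\,d\varpi_t$ is increasing, and convex in $\log t$. Therefore
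\begin{equation}\label{e:convex}
m(r)-m(r/2)\leq m(r)-m(t)\lesssim|\log t|\,\big(m(r)-m(r/2)\big)\quad\mbox{ for }0<t\leq r/2,
\end{equation}
and the first inequality also holds for $t=0$. Let $\beta$ be the K\"ahler form of $\A$. We can write $\varpi_r-\varpi_{r/2}=\ddc G\wedge\beta^{\dim\A-1}$, where $G$ is a smooth radial function which is positive on $\{|a|<r\}$ and vanishes elsewhere.

Denote by $\Gamma$ and $\Theta$ the direct images of $\varpi_r$ and $G\beta^{\dim\A-1}$ under the submersion $(a,x)\mapsto(x,f_a(x))$. These are smooth positive forms on $\Omega\times\C^k$, of bi-degrees $(k,k)$ and $(k-1,k-1)$, and $\Gamma$ is the average of the graphs of the maps $f_a$. The $1$-jet of $f_a$ at a point runs over an open set, and an average of complex planes over an open subset of the Grassmannian is strictly positive. Hence \emph{$\Gamma$ and $\Theta$ are strictly positive at $(x,y)$ if $y=f_a(x)$ for some $|a|<r$, and they are flat at all other points.}

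\medskip

Let $V^-$ (resp.\ $V^+$) be the open set of the last (resp.\ first) points of the $r$-chains which start (resp.\ end) in $V$. We have $V^+\cap V^-=V$. A form on $V$ is \emph{horizontal} (resp.\ \emph{vertical}) if it is the restriction of a smooth form on $U$ which is flat outside $V^-$ (resp.\ $V^+$). From now on, forms are considered on $V$, and $\langle S,R\rangle:=\int_VS\wedge R$. The operators $(f_a)_*$ and $f_a^*$ are defined by extending forms by zero and restricting the result to $V$.

\begin{lemma}\label{l:calculus}
Let $S$ be horizontal, let $R$ be vertical, and let $|a|<r$.
\begin{enumerate}
\item[{\rm (i)}] The form $(f_a)_*S$ is horizontal, $f_a^*R$ is vertical, and these operations commute with $d$ and $d^c$. Stokes' formula holds for $S\wedge R$ with no boundary term.
\item[{\rm (ii)}] Assume that $S$ and $R$ are real of complementary bi-degrees and that $R$ is positive and closed. Set $v(a):=\langle(f_a)_*S,R\rangle$. If $S$ is closed, then $v$ is constant. If $\ddc S\geq0$, then $v$ is psh and its means satisfy
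\[
m(r)-m(r/2)=\int_{V\times V}\ddc S(x)\wedge\Theta(x,y)\wedge R(y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde S$ be an extension of $S$ as in the definition, multiplied by a cut-off function with compact support in $U$ and equal to $1$ near $\overline V$. The usual push-forward of $\tilde S$ by $f_a$ is flat on $U\setminus V^-$. If $f_a(x)\in V$ with $x\in U$, then $x\in V^+$, so either $x\in V$ or $\tilde S$ is flat at $x$. Hence this push-forward restricts to $(f_a)_*S$ on $V$, and the operation commutes with derivatives. The case of $R$ is the same. The product of the two extensions is flat outside $V$, which gives Stokes' formula.

For (ii), $v$ is the integral over $x$ of $S(x)\wedge F^*R$, where $F(a,x):=f_a(x)$. By (i), this integration commutes with $d$ and $\ddc$. The assertions follow, the last one by the definition of $\Theta$.
\end{proof}

All the above properties are unchanged if we replace the maps $f_a$ by their inverses and exchange horizontal and vertical forms. We refer to this as \emph{reversing time}.

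\section{Closed eigenforms and the main degree}\label{s:forms}

Set $\Tc:=\int(f_a)_*\,d\varpi_r(a)$. The kernel $\Gamma^n$ of $\Tc^n$ is the average of the graphs of the maps $f_\xi$, restricted to the chains lying in $V$. By Lemma \ref{l:classes}(i), these graphs are closed in $V\times V$. So $\Gamma^n$ is a bounded smooth positive closed form. It is strictly positive at $(x,y)$ when an $r$-chain of length $n$ joins $x$ to $y$. Intersecting with the diagonal and using Lemma \ref{l:classes}(iii), we get
\begin{equation}\label{e:trace}
\#P_n(V)=\int_{\{x=y\}}\Gamma^n.
\end{equation}
Let $\Gamma^n_{s,s'}$ be the component of $\Gamma^n$ which acts on forms of bi-dimension $(s,s')$.

\begin{lemma}\label{l:PF}
For each $0\leq s\leq k$ there are a number $\rho_s>0$, a horizontal form $\Psi_s$ of bi-dimension $(s,s)$ and a vertical form $\Psi_s^*$ of bi-degree $(s,s)$, both strictly positive on $V$, such that $\Tc\Psi_s=\rho_s\Psi_s$, $\Tc^*\Psi^*_s=\rho_s\Psi^*_s$, $\langle\Psi_s,\Psi_s^*\rangle=1$, and
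\[
\rho_s^{-n}\,\Gamma^n_{s,s}\to\Psi_s^*(x)\wedge\Psi_s(y)\quad\mbox{ in }\mathcal C^1(V\times V).
\]
Moreover, $\|\Gamma^n_{s,s'}\|_{\mathcal C^1}\lesssim(\rho_s\rho_{s'})^{n/2}$.
\end{lemma}

\begin{proof}
The operator $\Tc$ is compact on the space of real $L^1$ forms of bi-dimension $(s,s)$. By Lemma \ref{l:classes}(i), if $S\neq0$ is positive and $K\subset V$ is compact, then $\Tc^nS$ is strictly positive on $K$ for all large $n$. The same is true for $\Tc^*$, even on weakly positive forms. It follows that the spectral radius $\rho_s$ is positive. The Krein--Rutman theorem \cite{KR} gives eigenforms $\Psi_s$ and $\Psi_s^*$ for $\rho_s$, which are then strictly positive. They are horizontal and vertical because of the flatness of $\Gamma$.

Set $\|S\|_*:=\min\langle S^++S^-,\Psi_s^*\rangle$, the minimum being over the decompositions $S=S^+-S^-$ into measurable positive forms. The operator $\rho_s^{-1}\Tc$ does not increase this norm. So it is an isometry on the finite-dimensional real space $E$ associated with the eigenvalues of modulus $\rho_s$. Suppose that $S\in E$ is non-zero and $\langle S,\Psi_s^*\rangle=0$. Both terms of an optimal decomposition of $S$ are non-zero. For large $n$, their images by $\Tc^n$ dominate a common non-zero positive form, so the norm decreases strictly. This is impossible. Hence $E=\R\Psi_s$, and $\rho_s^{-n}\Tc^n$ converges in norm to the projection onto $E$.

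Composing on both sides with the smooth kernel $\Gamma$ gives the convergence in $\mathcal C^1$. The bound on $\Gamma^n_{s,s'}$ follows from the Cauchy--Schwarz inequality for the positive form $\Gamma^n$, and from the same composition.
\end{proof}

\begin{proposition}\label{p:index}
The number $d:=\max_s\rho_s$ is attained at exactly one index $p$. The forms $\Psi:=\Psi_p$ and $\Psi^*:=\Psi_p^*$ are closed, and $d^{-n}\#P_n(V)\to1$.
\end{proposition}

\begin{proof}
By \eqref{e:trace} and Lemma \ref{l:PF}, we have $\#P_n(V)\lesssim d^n$.

\begin{claim}
The equality $\rho_s=\rho_{s+1}=d$ is impossible.
\end{claim}

Let $u(\xi)$ be the sum of $\|x_0\|^2$ over the fibre of $Z_n$ at $\xi$. This function is psh on $\{|a|<r'\}^n$, and $0\leq u\lesssim d^n$. Let $m(t_1,\ldots,t_n)$ be its mean for $\varpi_{t_1}\otimes\cdots\otimes\varpi_{t_n}$. Let $e_i$ be the decrease of $m$ when, starting from $(r,\ldots,r)$, we replace $t_i$ by $r/2$. By convexity, $e_i$ is at most $\log2$ times the derivative of $m$ with respect to $\log t_i$ at $(r,\ldots,r)$. The sum of these derivatives is the derivative of $m(t,\ldots,t)$ with respect to $\log t$. By convexity again, it is at most $m(r',\ldots,r')/\log(r'/r)$. Thus
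\begin{equation}\label{e:energy}
\sum_{i=1}^ne_i\lesssim d^n.
\end{equation}

Fix small balls $B_0,B_1\Subset V$ such that $\Theta$ is strictly positive on $\overline B_0\times\overline B_1$, and $i_0$ such that $\Gamma^{i_0}$ is strictly positive on $\overline B_0\times\overline B_0$. For $i>i_0$, Stokes' formula on $Z_n$ gives
\[
e_i=\int_{V^4}\omega(x_0)\wedge\Gamma^{i_0}(x_0,y_1)\wedge\Gamma^{i-1-i_0}(y_1,y_2)\wedge\Theta(y_2,y_3)\wedge\Gamma^{n-i}(y_3,x_0).
\]
Restrict this integral to $x_0,y_1,y_2\in B_0$ and $y_3\in B_1$. There, we have
\[
\Gamma^{i_0}\gtrsim\omega(x_0)^s\wedge\omega(y_1)^{k-s}\quad\mbox{ and }\quad\Theta\gtrsim\omega(y_2)^s\wedge\omega(y_3)^{k-1-s}.
\]
The resulting integral is the product of a mass of $\Gamma^{i-1-i_0}_{s,s}$ and a mass of $\Gamma^{n-i}_{s+1,s+1}$. By Lemma \ref{l:PF}, $e_i\gtrsim\rho_s^{\,i}\rho_{s+1}^{\,n-i}$ as soon as $i$ and $n-i$ are larger than some constant. If $\rho_s=\rho_{s+1}=d$, this contradicts \eqref{e:energy}. The Claim is proved.

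\medskip

Let now $s$ be such that $\rho_s=d$. Since $\Gamma^n$ is closed, each of the forms $\partial_x\Gamma^n_{s,s}$, $\bar\partial_x\Gamma^n_{s,s}$, $\partial_y\Gamma^n_{s,s}$, $\bar\partial_y\Gamma^n_{s,s}$ is either zero or opposite to a derivative of $\Gamma^n_{s\pm1,s}$ or $\Gamma^n_{s,s\pm1}$. By the Claim, these are $o(d^n)$. So $\Psi_s$ and $\Psi_s^*$ are closed. If $s<s'$ were two such indices, the integral of $\Psi_{s'}\wedge\Psi_s^*\wedge\omega^{s'-s}$ would be positive, and would vanish by Stokes' formula. Hence $p$ is unique. It follows that $d^{-n}\Gamma^n\to\Psi^*(x)\wedge\Psi(y)$, and \eqref{e:trace} gives the last assertion.
\end{proof}

For $0\leq t\leq r$, define $L_t:=d^{-1}\int(f_a)_*\,d\varpi_t(a)$, with $L_0=d^{-1}f_*$. We have $L_r\Psi=\Psi$ and $L_r^*\Psi^*=\Psi^*$. By Lemma \ref{l:calculus}(ii), if $S$ is a closed horizontal form of bi-dimension $(p,p)$ and $R$ is a positive closed vertical form of bi-degree $(p,p)$, then
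\begin{equation}\label{e:invariance}
\langle L_tS,\Psi^*\rangle=\langle S,\Psi^*\rangle\quad\mbox{ and }\quad\langle\Psi,L_t^*R\rangle=\langle\Psi,R\rangle\quad\mbox{ for all }t.
\end{equation}

\section{Decay of masses and monotonicity of the degrees}\label{s:decay}

We show in this section that, in dimension smaller than $p$, masses grow more slowly than $d^n$. The following is the key estimate.

\begin{proposition}\label{p:schwarz}
Assume that $p\geq1$. There are constants $c,C>0$ with the following property. Let $S$ be a positive closed horizontal form of bi-dimension $(p,p)$, and let $\phi$ be a smooth psh function on $\C^k$ with $0\leq\phi\leq A$ on $V$. Take $t_1,\ldots,t_n\in[0,r/2]$ and set $S_i:=L_{t_i}\cdots L_{t_1}(\ddc\phi\wedge S)$. Then
\begin{enumerate}
\item[{\rm (i)}] $\sum_{i=1}^n\|S_i\|_V\leq CA\langle S,\Psi^*\rangle$;
\item[{\rm (ii)}] if $0<t_1\leq\ldots\leq t_n$, then
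$\displaystyle\|S_n\|_V\leq CA\langle S,\Psi^*\rangle\prod_{i=2}^n\Big(1+\frac c{|\log t_i|}\Big)^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\Phi_i:=L_{t_i}\cdots L_{t_1}(\phi S)$, so that $S_i=\ddc\Phi_i$, and $b_i:=\langle\Phi_i,\Psi^*\rangle$. By \eqref{e:invariance}, we have $0\leq b_i\leq A\langle S,\Psi^*\rangle$.

Since $\Psi^*$ is invariant, $b_{i-1}-b_i=\langle(L_r-L_{t_i})\Phi_{i-1},\Psi^*\rangle$. By \eqref{e:convex} and Lemma \ref{l:calculus}(ii), this is at least $d^{-1}\langle S_{i-1},\Xi\rangle$, where
\[
\Xi(x):=\int_{y\in V}\Theta(x,y)\wedge\Psi^*(y).
\]
The form $\Xi$ is continuous on $\overline V$, and strictly positive at $x$ whenever $f_a(x)\in V$ for some $|a|<r$. This is the case on the compact set of the points $x\in\overline V$ such that $f_a(x)\in\overline V$ for some $|a|\leq r/2$. Only this set contributes to $S_i=L_{t_i}S_{i-1}$. Hence
\begin{equation}\label{e:lower}
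b_{i-1}-b_i\gtrsim\|S_i\|_V,
\end{equation}
which gives (i).

\medskip

We now bound $H_i:=b_i-b_n$ from above. Set $R_i:=L_{t_{i+1}}^*\cdots L_{t_n}^*\Psi^*$, with $R_n=\Psi^*$. We first check that $\|R_i\|_V\lesssim1$. The form $\Psi=L_r\Psi$ extends continuously to $\overline V$. It is strictly positive on the compact set of the points $f_a(x)\in\overline V$ with $x\in\overline V$ and $|a|\leq r/2$. Only this set contributes to $R_i=L^*_{t_{i+1}}R_{i+1}$. So $\|R_i\|_V\lesssim\langle\Psi,R_{i+1}\rangle=1$, by \eqref{e:invariance}.

The quantity $\langle L_r^j\Phi_i,R_{i+j}\rangle$ is equal to $b_n$ for $j=0$ and to $b_i$ for $j=n-i$. Therefore
\[
H_i=\sum_{j=0}^{n-i-1}\big\langle(L_r-L_{t_{i+j+1}})L_r^j\Phi_i,\,R_{i+j+1}\big\rangle.
\]
We apply \eqref{e:convex} and Lemma \ref{l:calculus}(ii) to each term. As $\Theta$ is bounded and the $t_i$ are increasing, the $j$-th term is $\lesssim|\log t_{i+1}|\,\|L_r^jS_i\|_V$. The form $S_i$ has bi-dimension $(p-1,p-1)$, so $\|L_r^jS_i\|_V\lesssim(\rho_{p-1}/d)^j\|S_i\|_V$. Since $\rho_{p-1}<d$, we obtain
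\begin{equation}\label{e:upper}
H_i\lesssim|\log t_{i+1}|\,\|S_i\|_V.
\end{equation}
By \eqref{e:lower} and \eqref{e:upper}, there is $c>0$ such that $H_{i-1}\geq(1+c/|\log t_{i+1}|)H_i$ for $1\leq i\leq n-1$. Finally, $\|S_n\|_V\lesssim H_{n-1}$ by \eqref{e:lower}, and $H_0\leq A\langle S,\Psi^*\rangle$. This proves (ii).
\end{proof}

The next lemma allows us to pass to lower dimensions.

\begin{lemma}\label{l:stokes}
Let $K\subset V$ be compact and let $K'\subset V$ be a compact neighbourhood of $K$. Let $S$ be a positive closed horizontal form of bi-dimension $(s+1,s+1)$ and let $\phi$ be as above. If all the entries of $\xi$ satisfy $|a_i|<r$, then
\[
\|(f_\xi)_*(\ddc\phi\wedge S)\|_K\lesssim A\,\|(f_\xi)_*S\|_{K'}.
\]
\end{lemma}

\begin{proof}
Let $\chi\geq0$ be a cut-off function equal to $1$ on $K$ and supported by $K'$. The left-hand side is at most $\langle(f_\xi)_*(\ddc\phi\wedge S),\chi\omega^s\rangle=\langle(f_\xi)_*(\phi S),\ddc\chi\wedge\omega^s\rangle$.
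\end{proof}

\begin{proposition}\label{p:monotone}
The degrees of the isolated set $\Lambda_V$ satisfy $\lambda_0\leq\ldots\leq\lambda_p=d\geq\ldots\geq\lambda_k$. Moreover, $\lambda_{p,n}\asymp d^n$ and $\sum_nd^{-n}\lambda_{s,n}<\infty$ for $s\neq p$.
\end{proposition}

\begin{proof}
Let $K\subset V$ be a compact neighbourhood of $\Lambda_V$. Both $K$ and $\overline V$ are isolating neighbourhoods. For $s\leq p$, since $\Psi$ is bounded and strictly positive, we have
\[
\lambda_{s,n}(K)\lesssim\|(f^n)_*(\omega^{p-s}\wedge\Psi)\|_K\lesssim\lambda_{s,n}(\overline V).
\]
By \eqref{e:invariance}, $\langle(f^n)_*\Psi,\Psi^*\rangle=d^n$. Hence $\lambda_{p,n}(K)\lesssim d^n\lesssim\lambda_{p,n}(\overline V)$. Lemma \ref{l:stokes} and Proposition \ref{p:schwarz}(i), applied with $\phi=\|x\|^2$ and no perturbation, give the monotonicity and the summability for $s<p$. We conclude by \eqref{e:shift} and by reversing time.
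\end{proof}

We now apply the above estimates to discs, which are not closed. In the statement, $f_\xi(\Delta)$ denotes the image of the points of $\Delta$ whose chain stays in $V$. For $s=0$, the volume is the number of points.

\begin{proposition}\label{p:discs}
Let $s<p$, $0<\eps<1$, $0<\gamma\leq r/2$, and let $K\subset V$ be compact. Consider a holomorphic embedding $\varphi\colon\B^s\times\B^{k-s}\to K$, and set $\Delta_w:=\varphi(\frac12\B^s\times\{w\})$. Choose $w$ uniformly in the ball of radius $e^{-2\eps n}$, and choose independently each entry $a_i$ of $\xi=(a_1,\ldots,a_n)$ with law $\varpi_{t_i}$, where $t_i:=\gamma e^{-\eps(n-i)}$. Then, for large $n$,
\[
\mathbb E\,\vol\big(K\cap f_\xi(\Delta_w)\big)\lesssim n^{4k-c/\eps}d^n.
\]
Here $c$ is as in Proposition \ref{p:schwarz}. The implicit constant depends on $\varphi$ only through a bound for $D\varphi$ and its inverse.
\end{proposition}

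\begin{proof}
We use the coordinates $(z,w)$ given by $\varphi$. Let $\varrho(z)\geq0$ be a smooth convex function which vanishes for $\|z\|\leq1/2$ and is at least $1$ for $\|z\|\geq2/3$. The function
\[
\psi:=\log\big(\|w\|^2+e^{4\eps n(\varrho(z)-1)}\big)
\]
is smooth and psh, and $|\psi|\lesssim n$. Where $\|z\|\geq2/3$ or $\|w\|\geq2/3$, its first and second derivatives are $O(n)$ and $O(n^2)$, respectively. Let $\chi$ be a cut-off function with compact support in the chart, equal to $1$ where $\|z\|,\|w\|\leq3/4$. For a large constant $C$, set
\[
\phi:=\chi\psi+Cn^2(1+\|x\|^2)\quad\mbox{ and }\quad S:=\ddc\big(\chi\psi(\ddc\psi)^{k-p-1}\big)+Cn^{2k}\Psi,
\]
where the first term of $S$ is omitted if $p=k$. The terms containing derivatives of $\chi$ are absorbed by the last ones, since $\Psi$ is strictly positive on $K$. So $\phi$ is psh with $0\leq\phi\lesssim n^2$ on $V$, the form $S$ is closed and horizontal, and
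\[
\ddc\phi\geq\chi\,\ddc\psi,\qquad S\geq\chi(\ddc\psi)^{k-p},\qquad\langle S,\Psi^*\rangle=Cn^{2k}.
\]
For $\|z\|<1/2$ we have $\psi=\log(\|w\|^2+e^{-4\eps n})$. Hence $(\ddc\phi)^{p-s}\wedge S$ dominates a constant times the average of the currents $[\Delta_w]$.

We apply Lemma \ref{l:stokes} $p-1-s$ times, average over $\xi$, and apply Proposition \ref{p:schwarz}(ii). The expectation in the statement is then bounded by a constant times
\[
n^{2(p-s)+2k}\,d^n\prod_{j=0}^{n-2}\Big(1+\frac c{|\log\gamma|+\eps j}\Big)^{-1}\lesssim n^{4k-c/\eps}d^n.\qedhere
\]
\end{proof}

\section{Hyperbolicity of the measures of maximal entropy}\label{s:hyperbolic}

In this section and in the next one, we quote results about diffeomorphisms of closed manifolds. Let us explain why they apply. Extend $f$ from a neighbourhood of $\overline U$, and $f^{-1}$ from a neighbourhood of $f(\overline U)$, to smooth self-maps $\tilde f$ and $\tilde g$ of a large real torus $\mathbb T$ of dimension $2k$. Let $\kappa$ be a diffeomorphism of $\mathbb T$ which fixes $0$ and has a very small differential there. Then
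\[
F(x,y):=\big(\tilde f(x)+\kappa(y),\;x-\tilde g(\tilde f(x)+\kappa(y))\big)
\]
is a $\mathcal C^\infty$ diffeomorphism of $\mathbb T^2$. We have $F(x,0)=(f(x),0)$ near $\overline U$, and the normal direction is contracted. So $\Lambda\times\{0\}$ is isolated for $F$, and $F$ has there the same local unstable manifolds as $f$.

\begin{theorem}\label{t:hyperbolic}
Every ergodic measure $\nu$ on $\Lambda_V$ with $h_\nu(f)\geq\log d$ has $p$ positive and $k-p$ negative Lyapunov exponents.
\end{theorem}

By reversing time, it is enough to prove that $\nu$ has at least $p$ positive exponents. We assume that it has exactly $s<p$ of them, and we look for a contradiction. We use the following two facts from \cite{LY1,LY2}.

\medskip

\emph{Lyapunov charts.} Let $\lambda>0$ be smaller than all the positive exponents, and let $\delta>0$ be small with respect to $\lambda$. On an invariant subset of $\Lambda_V$ of full measure, there are a measurable function $\ell\geq1$ with $\ell\circ f^{\pm1}\leq e^\delta\ell$, and complex linear isomorphisms $C_x\colon\C^s\times\C^{k-s}\to\C^k$ with $\|C_x\|\leq2$ and $\|C_x^{-1}\|\leq\ell(x)$, the product being endowed with the maximum norm. Read $f$ in the charts $x+C_x(\cdot)$ and $f(x)+C_{f(x)}(\cdot)$. On the ball of radius $1/\ell(x)$, its differential is within $\delta$ of a block diagonal matrix $(A^u,A^{cs})$ with
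\[
\|(A^u)^{-1}\|\leq e^{-\lambda}\quad\mbox{ and }\quad\|A^{cs}\|\leq e^\delta.
\]
The local unstable manifold of $x$ is the graph of a holomorphic $1$-Lipschitz map $g_x$ on the ball of radius $1/\ell(x)$ of $\C^s$, with $g_x(0)=0$. Its image is a graph which contains that of $g_{f(x)}$, and $f^{-1}$ contracts these graphs in the charts.

\emph{Unstable entropy} \cite[Section 7.2]{LY2}. Let $d^u$ be the intrinsic distance on the unstable manifolds, and let $\nu_y$ be the conditional measures for a measurable partition subordinate to them. Then, for almost every $y$,
\begin{equation}\label{e:LY}
h_\nu(f)=\lim_{\eta'\to0}\liminf_{n\to\infty}-\frac1n\log\nu_y\big\{y':d^u(f^iy,f^iy')<\eta'\mbox{ for }0\leq i<n\big\}.
\end{equation}

\medskip

We set $\eps:=6\delta$ and take $\delta$ so small that $4k-c/\eps\leq-3$. Fix a large $L$ such that $\Pc:=\{\ell\leq L\}$ has positive measure and the points within distance $10/L$ of $\Lambda_V$ form a compact subset $K$ of $V$. Fix $\eta>0$ such that, for $x\in\Pc$, the intrinsic ball $B^u(x,\eta)$ lies in the graph of $g_x$ over the ball of radius $1/(4L)$.

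\begin{lemma}\label{l:count}
There is $n_0$ such that, for all $x\in\Pc$ and $n\geq n_0$, the set $f^n(B^u(x,\eta))\cap\Pc$ is covered by at most $n^{-2}d^n$ balls $B^u(y,\eta)$ with $y\in\Pc$.
\end{lemma}

\begin{proof}
Let $E$ be a finite subset of $f^n(B^u(x,\eta))\cap\Pc$ whose points are at mutual $d^u$-distance at least $\eta$. It is enough to show that $\#E\lesssim n^{-3}d^n$. We use Proposition \ref{p:discs} with
\[
\varphi(z,w):=x+C_x\big(z/L,\;g_x(z/L)+w/L\big)
\]
and with a constant $\gamma$ which is small in terms of $\delta$, $L$ and $\eta$. The discs $\Delta_w$ are translates of $\Delta_0$, which is a piece of the unstable manifold of $x$. Fix any $w$ and $\xi$ with $\|w\|\leq e^{-12\delta n}$ and $|a_i|\leq\gamma e^{-6\delta(n-i)}$.

For $y\in E$, set $y_i:=f^{i-n}(y)$ and $R_i:=\gamma^{1/2}e^{-2\delta(n-i)}$. We have $\ell(y_i)\leq Le^{\delta(n-i)}$. In the charts at $y_{i-1}$ and $y_i$, the map $f_{a_i}$ differs from $f$ by $O(L\gamma e^{-5\delta(n-i)})$ in $\mathcal C^1$ norm. This is much smaller than both $\delta$ and $R_i$.

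For large $n$, the graph of $g_{y_0}$ over the ball of radius $2R_0$ lies in $\Delta_0$. So, in the chart at $y_0$, the disc $\Delta_w$ contains the graph of a $1$-Lipschitz holomorphic map $h_0$ on the ball of radius $R_0$, with $\|h_0-g_{y_0}\|\leq4Le^{-11\delta n}$. We now apply the graph transform. Assume that $h_{i-1}$ is $1$-Lipschitz on the ball of radius $R_{i-1}$ and that $\|h_{i-1}-g_{y_{i-1}}\|\leq R_{i-1}/2$. Since $\delta$ is small with respect to $\lambda$, the image of its graph by $f_{a_i}$ contains the graph of a $1$-Lipschitz holomorphic map $h_i$ on the ball of radius $R_i$, and
\[
\|h_i-g_{y_i}\|\leq e^{3\delta}\|h_{i-1}-g_{y_{i-1}}\|+O\big(L\gamma e^{-5\delta(n-i)}\big).
\]
By induction, $\|h_i-g_{y_i}\|\lesssim\gamma e^{-5\delta(n-i)}+e^{-8\delta n}e^{-3\delta(n-i)}$, with a constant independent of $\gamma$. This is smaller than $R_i/2$ when $\gamma$ is small and $n$ is large, so the construction continues up to $i=n$. We obtain a set $D_y\subset\Delta_w$ such that $f_\xi(D_y)$ is the graph of $h_n$, whose volume is $\gtrsim1$. The chains starting in $D_y$ are within distance $O(R_i)$ of $y_i$ at time $i$, hence stay in $K$.

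We claim that the sets $D_y$ are pairwise disjoint. Assume that $D_y$ meets $D_{y'}$. Then $\|y_i-y_i'\|=O(R_i)$ for all $i$. As $R_i\leq\gamma^{1/2}L^2/\ell(y_i)^2$, the point $y_i'$ lies in the ball of radius $1/\ell(y_i)$ of the chart at $y_i$. Both $y_0$ and $y'_0$ belong to the graph $\Delta_0$, so $d^u(y_0,y_0')\lesssim R_0$, and $y_0'$ is on the graph of $g_{y_0}$. By induction, $y'_i$ is on the graph of $g_{y_i}$ for all $i$. For $i=n$ we get $d^u(y,y')\lesssim\gamma^{1/2}$. For small $\gamma$, this forces $y=y'$.

Thus $\#E\lesssim\vol(K\cap f_\xi(\Delta_w))$ for all such $w$ and $\xi$. The lemma follows from Proposition \ref{p:discs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyperbolic}]
We can assume that $\sum_{n\geq n_0}n^{-2}\leq1/2$. For $y\in\Pc$, set $\tau_0(y):=0$, and let $\tau_{j+1}(y)$ be the first time $\tau\geq\tau_j(y)+n_0$ such that $f^\tau(y)\in\Pc$. By the ergodic theorem, there is a constant $T$ such that, for almost every $y\in\Pc$, we have $\tau_j(y)\leq Tj$ for all large $j$. Choose $\alpha>0$ with $e^{\alpha T}<2$.

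By \eqref{e:LY}, there are $\eta'>0$, an integer $j_0$ and a set $Y\subset\Pc$ of positive measure with the following properties. For $y\in Y$ and $j,n\geq j_0$, we have $\tau_j(y)\leq Tj$, and the set in \eqref{e:LY} has $\nu_y$-measure at most $d^{-n}e^{\alpha n}$. Choose $x\in Y$ such that $Y':=Y\cap B^u(x,\eta)$ has positive $\nu_x$-measure.

Apply Lemma \ref{l:count} $j$ times, for all the possible values of $\tau_1,\tau_2-\tau_1,\ldots,\tau_j-\tau_{j-1}$. We obtain a covering of $Y'$ by sets $f^{-\tau}(B^u(y,\eta))$, with $y\in\Pc$ and $j\leq\tau\leq Tj$, such that the sum of $d^{-\tau}$ over all these sets is at most
\[
\Big(\sum_{n\geq n_0}n^{-2}\Big)^j\leq2^{-j}.
\]
Since $f^{-1}$ contracts the unstable graphs, each of these sets splits into a bounded number of pieces which have $d^u$-diameter less than $\eta'$ at all times $0\leq i\leq\tau$. Hence $\nu_x(Y')\lesssim e^{\alpha Tj}2^{-j}$ for all $j\geq j_0$. Letting $j$ tend to infinity gives a contradiction.
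\end{proof}

Such measures do exist.

\begin{lemma}\label{l:existence}
There is an ergodic measure on $\Lambda_V$ with entropy at least $\log d$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:monotone}, $\lambda_{p,n}(\overline V)\gtrsim d^n$. So, for each $n$, there is an affine subspace $D$ of dimension $p$ such that $f^n(D\cap\overline V_n)$ has volume $\gtrsim d^n$. Fix $\alpha>0$. By Yomdin's theorem \cite{Yomdin}, there is $\eps'>0$ such that the image by $f^n$ of the part of $D\cap\overline V_n$ contained in any $(n,\eps')$-Bowen ball has volume $\lesssim e^{\alpha n}$, uniformly in $D$. Hence $\overline V_n$ contains an $(n,\eps')$-separated set with $\gtrsim d^ne^{-\alpha n}$ points. The usual proof of the variational principle then gives an invariant measure on $\Lambda_V$ with entropy at least $\log d-\alpha$. Entropy is upper semicontinuous for $\mathcal C^\infty$ maps \cite{Newhouse2}. We let $\alpha$ tend to $0$ and take an ergodic component.
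\end{proof}

\section{Equidistribution of periodic points}\label{s:periodic}

We use the following form of the coding theorems of Ben Ovadia \cite{BenOvadia} and Buzzi \cite{Buzzi}, see also \cite{LZ2}. Let $\nu$ be an ergodic hyperbolic measure of a smooth diffeomorphism $F$ of a closed manifold. Then there are an irreducible countable Markov shift $(\Sigma,\sigma)$ and an injective H\"older continuous map $\pi$ on $\Sigma$ such that $\pi\circ\sigma=F\circ\pi$ and $\nu(\pi(\Sigma))=1$. Moreover, $\pi$ sends periodic points to hyperbolic periodic points with the same unstable dimension as $\nu$.

The next lemma is the argument of \cite{LZ2,LZ3}, localized near $\Lambda$. It holds for any $f$ and $\Lambda$ as in the Introduction.

\begin{lemma}\label{l:coding}
Let $\nu$ be an ergodic hyperbolic measure on $\Lambda$ with $h_\nu(f)\geq\log d$ for some $d\geq1$. Let $Q_n$ be the set of the points of $P_n$ whose orbit lies in a given neighbourhood of $\supp\nu$, and assume that $\#Q_n\leq(1+o(1))d^n$. Then $h_\nu(f)=\log d$, the measure $\nu$ is Bernoulli, and $d^{-n}\sum_{x\in Q_n}\delta_x\to\nu$. All but $o(d^n)$ points of $Q_n$ are hyperbolic, with the same unstable dimension as $\nu$.
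\end{lemma}

\begin{proof}
Apply the coding theorem to the diffeomorphism $F$ of Section \ref{s:hyperbolic}, and let $\tilde\nu$ be the lift of $\nu$. Fix a large $j$. Let $\Sigma'$ be the set of the sequences all of whose subwords of length $2j+2$ have positive $\tilde\nu$-measure. It has full measure and, by ergodicity, is conjugate to an irreducible Markov shift. As $\pi$ is uniformly continuous, $\pi(\Sigma')$ lies in a small neighbourhood of $\supp\nu$, hence in $\Lambda$. So $\pi$ embeds the fixed points of $\sigma^n$ in $\Sigma'$ into $Q_n$.

It follows that the Gurevich entropy of $\Sigma'$ is at most $\log d$. By Gurevich's theorems, see \cite[Chapter 7]{Kitchens}, it is equal to $h_\nu(f)=\log d$, the shift $\Sigma'$ is positive recurrent, and $\tilde\nu$ is its maximal Markov measure. Let $q'$ be the period of $\Sigma'$. By the renewal theorem, a cylinder $B$ contains $(q'\tilde\nu(B)+o(1))d^n$ fixed points of $\sigma^n$, as $n$ tends to infinity along the multiples of $q'$. The bound on $\#Q_n$ forces $q'=1$. It also shows that these points account for all but $o(d^n)$ points of $Q_n$, and that they equidistribute towards $\tilde\nu$. Finally, $\tilde\nu$ is a mixing Markov measure of finite entropy, hence it is Bernoulli, see \cite{Sarig}.
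\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:degrees}]
Let $q$ be as in Lemma \ref{l:classes}. For each class $V$, let $d_V$ be the number given by Proposition \ref{p:index} for $f^q$. By Lemma \ref{l:existence}, there is an ergodic measure for $f^q$ on $\Lambda_V$ with entropy at least $\log d_V$. By Theorem \ref{t:hyperbolic}, any such measure is hyperbolic. By Proposition \ref{p:index} and Lemma \ref{l:coding}, it has entropy $\log d_V$, it is Bernoulli, and it is the limit of the periodic points in $V$. In particular, it is unique.

Every ergodic measure, and in particular every periodic orbit, belongs to one class. So $e^{qh}=\max_Vd_V$, and we obtain (i) and (ii), the measures $\mu_j$ being those of the classes with $d_V=e^{qh}$. Theorem \ref{t:degrees} follows from the last assertion of Lemma \ref{l:classes}, Proposition \ref{p:monotone} and Theorem \ref{t:hyperbolic}.

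By (ii), $h$ is the limit of $(\log\#P_{n!})/n!$. Let $g$ be close to $f$. Then $g$ is injective near $W$, and $W$ is an isolating neighbourhood for all the maps $f+t(g-f)$ with $|t|<2$. For each $n$, their periodic points of period $n$ form a ramified covering of this disc. So $f$ and $g$ have the same numbers $\#P_n$, and hence the same entropy.

The fixed point index of an isolated fixed point of a holomorphic map is its multiplicity. Apply the Lefschetz formula to the map induced by $f$ on a filtration pair of $\Lambda$ \cite{FR}. It shows that $\#P_n$ is a finite sum of terms $\pm\theta^n$, where the numbers $\theta$ are algebraic integers independent of $n$. As $e^{-hqn}\#P_{qn}\to m\neq0$, the number $e^{hq}$ is one of the $\theta^q$. So $e^h$ is an algebraic integer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:henon}]
The set $\Lambda$ of the points whose full orbit is defined is compact and isolated. Let us first check that $\#P_n=d^n$. Denote the points of the graph of $f^n$ by $((z_0,w_0),(z_n,w_n))$, and fix $(z^*,w^*)\in M\times N$. For $0\leq t\leq1$, consider on this graph the equations
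\[
z_n=tz_0+(1-t)z^*\quad\mbox{ and }\quad w_0=tw_n+(1-t)w^*.
\]
By convexity, their solutions stay in a compact set, so their number does not depend on $t$. It is $\#P_n$ for $t=1$, and it is $d^n$ for $t=0$ by the definition of $d$.

Theorem \ref{t:main}(ii) now gives $h=\log d$ and $m=1$. So $f^q$, and hence $f$, has a unique measure of maximal entropy, and this measure is hyperbolic. It is equal to $\mu$, which has entropy $\log d$ \cite{DS}. We apply Lemma \ref{l:coding} to $f$ and $\mu$, with $Q_n=P_n$.

It remains to see that the index of the class carrying $\mu$ is the integer $p$ in the statement. By Proposition \ref{p:monotone}, it is enough to show that $\lambda_{s,n}=o(d^n)$ for $s\neq p$. We use here the horizontal and vertical forms of $M\times N$, and shrink this domain slightly if necessary. By \cite[Lemma 2.3]{BDR}, there are smooth positive closed forms $S$ and $R$, which are respectively horizontal of bi-dimension $(p,p)$ and vertical of bi-degree $(p,p)$, and which are strictly positive on $W$. Let $R_t$ be a smooth radial average of the translates of $R$ by vectors of size less than $t$. For small $t$, we have $R_t-R_{t/2}=\ddc\Xi$, where $\Xi$ is vertical, positive, and strictly positive on $W$. By \cite{DS}, the sequences $d^{-n}(f^n)^*R_t$ and $d^{-n}(f^n)^*R_{t/2}$ converge to the same current. Testing against $\|x\|^2S$, we obtain
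\[
\lambda_{p-1,n}\lesssim\int(f^n)_*(\omega\wedge S)\wedge\Xi=o(d^n).
\]
The proof of \cite[Proposition 4.1]{BDR} and \eqref{e:shift} give the same estimate for all $s<p$. The case $s>p$ follows by considering $f^{-1}$.
\end{proof}

\end{document}
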